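\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Alt}{\mathfrak{A}_{12}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Varieties with Tate motive and no rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

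\begin{abstract}
We construct a smooth projective surface over the function field of a complex curve which has no rational point, although its integral Chow motive is that of the plane blown up at nine rational points. Thus Serre's question on acyclic varieties has a negative answer even for varieties with Tate motive. We also construct simply connected examples with no closed point of degree below a given bound, and simply connected universally $\CH_0$-trivial varieties without rational points over the function field of every complex curve.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about varieties over $C_1$ fields is to decide which geometric conditions force a rational point. Over a finite field a condition on cycles is enough: by Esnault~\cite{Esnault}, a smooth projective variety whose Chow group of zero-cycles is $\ZZ$ over every algebraically closed extension has a rational point. Over the function field of a complex curve, Graber, Harris and Starr~\cite{GHS} proved that rational connectedness is enough. Serre~\cite[p.~152]{GS} had asked whether the vanishing of $H^i(X,\OO_X)$ for all $i>0$ already suffices over such a field.

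Graber, Harris, Mazur and Starr~\cite{GHMS} answered this in the negative with an Enriques surface. Lafon~\cite{Lafon} found an Enriques surface with no point over $\CC((t))$, and Starr~\cite{Starr} found one over $\CC(t)$ with a zero-cycle of degree one but no point. Ottem and Suzuki~\cite{OS} constructed Enriques surfaces, and analogues of higher dimension, all of whose zero-cycles have even degree. None of these varieties is acyclic with \emph{integral} coefficients: each has torsion in its geometric Picard group or lacks a zero-cycle of degree one. So they leave open the integral form of Serre's question.

Recall that $X$ is \emph{universally $\CH_0$-trivial} if $\deg:\CH_0(X_F)\to\ZZ$ is bijective for every extension $F$ of the ground field. Then $X$ has a zero-cycle of degree one and its unramified cohomology is trivial in every cycle module (Merkurjev~\cite{Merkurjev}). We say that $X$ \emph{has Tate motive} if its integral Chow motive $M(X)$, over the ground field, is a direct sum of powers of the Lefschetz motive $\LL$. This is a much stronger condition. It says that, as for a cellular variety, none of the Chow groups of $X$ changes under any field extension (Totaro~\cite[Theorem~4.1]{Totaro}).

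\begin{question}
Let $X$ be a smooth projective variety over the function field of a complex curve. If $X$ is universally $\CH_0$-trivial, or even has Tate motive, must it have a rational point?
\end{question}

Over other fields there are homogeneous varieties with a zero-cycle of degree one and no point (Parimala~\cite{Parimala}), but rationally connected examples are excluded here by~\cite{GHS}. To our knowledge, no variety with Tate motive and no rational point was known over any field. We show that both parts of the Question have a negative answer.

\begin{maintheorem}
Let $K_0$ be the function field of a complex curve, and let $d\ge1$.
\begin{enumerate}
\item Over some finite extension of $K_0$ there is a smooth projective surface $X$ with
\[
M(X)\cong \mathbf{1}\oplus\LL^{\oplus10}\oplus\LL^{2}
\]
which has no closed point of degree less than $12$.
\item Over some finite extension of $K_0$ there is a simply connected smooth projective variety $Y$ with Tate motive which has no closed point of degree at most $d$. For $d=1$ one can take $\dim Y=4$.
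\item Over $K_0$ itself there is a simply connected smooth projective variety $Z$ which has the integral Chow motive of a smooth projective $K_0$-rational variety, and has no closed point of degree at most $d$. In particular $Z$ is universally $\CH_0$-trivial.
\end{enumerate}
Each of these varieties has a point over every completion of its ground field.
\end{maintheorem}

Here a variety is called simply connected if every embedding of its ground field in $\CC$ gives a simply connected manifold. The dimension in (1) is the least possible, since the only curve with Tate motive is $\PP^1$.

The surface $X$ is a torsor under a rational elliptic surface $J$, with many multiple fibers whose multiplicities are distinct primes. As in Bloch, Kas and Lieberman~\cite{BKL}, multiplication maps compare the zero-cycles of $X$ with those of other torsors. One prime at a time, they reduce us to torsors with a single multiple fiber, and these are rational surfaces. This gives the motive of $X$ over the ground field. (Over $\CC$ the corresponding statement is known, by~\cite{BKL}, \cite[Proposition~1.9]{ACP} and~\cite{Totaro}.)

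A rational point, on the other hand, has to satisfy conditions at all the multiple fibers at once. That multiple fibers make rational points scarce was observed by Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer~\cite{CSS}. The plan of confining the points to few fibers and then obstructing those fibers comes from Poonen~\cite{Poonen}; see also~\cite{KPS}. Our difficulty is that each new multiple fiber requires an extension of the ground field, over which new points may appear. We control the degree and the ramification of this extension independently of the position of the fiber. We can then bound the heights of all points of the relevant degree in advance, and place the last multiple fiber so that it obstructs all of them that do not lie on a nodal fiber. The twelve nodal fibers are permuted transitively by the Galois group.

In Section~\ref{sec:construction} we construct the surfaces and compute their motives. In Section~\ref{sec:points} we locate their points of small degree. Parts (1) and (2) of the Theorem are proved in Section~\ref{sec:examples}, and part (3) in Section~\ref{sec:weil}.

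\section{Elliptic surfaces with Tate motive}
\label{sec:construction}

A \emph{function field} will always mean the function field of a complex curve. Such a field has trivial Brauer group and cohomological dimension one. Varieties are geometrically integral, a bar denotes passage to an algebraic closure, and cohomology is \'etale unless the coefficients are coherent.

A smooth projective variety has Tate motive if and only if the class of its diagonal is a sum of exterior products of integral cycles. Indeed, such an expression is the same as a factorization of the identity of the motive through a finite sum of powers of $\LL$. A summand of such a sum is again one, because $\Hom(\LL^i,\LL^j)$ is $\ZZ$ for $i=j$ and $0$ otherwise. A Tate motive is determined by its Betti numbers.

\begin{definition}
A \emph{split pencil} over a function field $K_0$ is a pencil of plane cubics over $K_0$ with nine distinct $K_0$-rational base points and exactly twelve geometric singular members.
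\end{definition}

Fix a split pencil, and let $j:J\to\PP^1$ be the elliptic surface obtained by blowing up the base points. Its Euler number is $12$, so the singular fibers are irreducible nodal curves. Choose a coordinate $u$ on $\PP^1$ such that the fiber at $\infty$ is smooth, and let $D\in K_0[u]$ be the monic polynomial of degree $12$ whose roots give the singular fibers. Put
\[
T=\PP^1\setminus\{D=0\},\qquad E=j^{-1}(T).
\]
We regard $E\to T$ as an elliptic scheme, with an exceptional curve as zero section. The Mordell--Weil group $E(\overline{K}_0(u))$ is the quotient of $\Pic\overline{J}$ by the unimodular sublattice spanned by the fiber and the zero section. Hence it is torsion-free, with trivial Galois action.

Let $\Phi\subset J\times T$ be the divisor $\{(y,a): j(y)=a\}$. It is isomorphic to $E$ over $T$. We say that a finite group \emph{involves} the alternating group $\Alt$ if $\Alt$ is a quotient of one of its subgroups. Since $\Alt$ is simple, the groups that do not involve it are closed under subgroups, quotients and extensions.

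\begin{lemma}\label{lem:cover}
Let $\ell$ be a prime. There are a connected finite \'etale Galois cover $V_\ell\to T$ with group $G_\ell$ and a class
\[
\gamma\in H^2\bigl((J\times V_\ell)\setminus\Phi_{V_\ell},\mu_\ell\bigr)
\]
with the following properties.
\begin{enumerate}
\item $|G_\ell|\le\ell^{22}$, and $G_\ell$ does not involve $\Alt$.
\item The residue $\rho\in H^1(\Phi_{V_\ell},\ZZ/\ell)$ of $\gamma$ is nonzero on every geometric fiber of $\Phi_{V_\ell}\to V_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g:(J\times T)\setminus\Phi\to T$ be the projection. The odd cohomology of $\overline J$ vanishes, and $H^2(\overline J,\mu_\ell)=(\ZZ/\ell)^{10}$ has trivial Galois action. The class of a fiber is nonzero in this group, since $j$ has a section. So the relative Gysin sequence of $\Phi$ gives $R^1g_*\mu_\ell=0$ and an exact sequence of locally constant sheaves
\[
0\to(\ZZ/\ell)^9\to R^2g_*\mu_\ell\to (R^1j_*\ZZ/\ell)|_T\to0,
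\]
in which the surjection is the residue.

Let $G_\ell$ be the monodromy group of the middle sheaf, and let $V_\ell\to T$ be the corresponding cover. The group $G_\ell\subset\GL_{11}(\mathbb F_\ell)$ fixes a subspace of dimension $9$ pointwise. So it has order at most $\ell^{22}$, and it is an extension of a subgroup of $\GL_2(\mathbb F_\ell)$ by an abelian group. The Sylow $3$-subgroups of $\GL_2(\mathbb F_\ell)$ are abelian and those of $\Alt$ are not. This proves (1).

Choose a section of $R^2g_*\mu_\ell$ over $V_\ell$ with nonzero residue. Since $V_\ell$ is an affine curve over a field of cohomological dimension one, $H^3(V_\ell,\mu_\ell)=0$. As $R^1g_*\mu_\ell=0$, the Leray spectral sequence shows that the section lifts to a class $\gamma$.
\end{proof}

Let $F\supset K_0$ be a field, let $x\in V_\ell(F)$ lie over $a\in T(F)$, and put $U=T_F\setminus\{a\}$. The class $\gamma$ gives a Brauer class $\gamma_x$ on $J_F\setminus j^{-1}(a)$. Since $R^2j_*\mathbb G_m=0$ \cite[Corollaire~3.2]{Brauer}, the Leray spectral sequence and the zero section give a homomorphism $\Br(E_U)\to H^1(U,E)$. Let
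\[
\alpha_x\in H^1(U,E)
\]
be the image of $\gamma_x$. It is killed by $\ell$. For an extension $F'$ of $F$ and a point $s\in U(F')$, the specialization $\alpha_x(s)\in H^1(F',E_s)$ vanishes if and only if $\gamma_x|_{E_s}$ comes from $\Br(F')$.

We now spread these objects out. Let $B^\circ$ be a sufficiently small smooth affine curve with function field $K_0$, on which the coefficients of $D$ are regular, and put
\[
\mathcal T=\PP^1_{B^\circ}\setminus\{D=0\}.
\]
Then $E$ extends to an elliptic scheme $\mathcal E\to\mathcal T$, and $V_\ell$ extends to a finite \'etale cover $\mathcal V_\ell\to\mathcal T$. The restriction of $\gamma$ extends to the complement in $\mathcal E\times_{B^\circ}\mathcal V_\ell$ of the smooth divisor $\mathcal E\times_{\mathcal T}\mathcal V_\ell$. Since $\mathcal V_\ell$ is connected, the residue $\rho$ is still nonzero on every geometric fiber.

For two distinct points $s,a$ of $\PP^1$ over a field with a discrete valuation $v$, we write $(s\cdot a)_v$ for the intersection number of the corresponding sections of $\PP^1$ over the valuation ring.

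\begin{lemma}\label{lem:local}
Let $k$ be an algebraically closed field, $R=k[[z]]$ and $F=k((z))$, with valuation $v$. Suppose that $K_0\subset F$ and $\OO(B^\circ)\subset R$. Let $x\in V_\ell(F)$ lie over $a$, and let $s\in\mathcal T(R)$ be different from $a$. If $\alpha_x(s)=0$, then $\ell$ divides $(s\cdot a)_v$.
\end{lemma}

\begin{proof}
We may assume that $\nu=(s\cdot a)_v$ is positive. Then $a$ and $s$ have the same reduction, so $a\in\mathcal T(R)$ and $x\in\mathcal V_\ell(R)$. Let $\mathcal E_s$ be the pullback of $\mathcal E$ by $s$, and let $E_0$ be its closed fiber. The point $x$ defines a morphism $\mathcal E_s\to\mathcal E\times_{B^\circ}\mathcal V_\ell$. It pulls the divisor $\mathcal E\times_{\mathcal T}\mathcal V_\ell$ back to $\nu E_0$, and it identifies $E_0$ with a geometric fiber of this divisor over $\mathcal V_\ell$. By the functoriality of residues \cite[\S\S2.3, 3.7]{CS}, the residue of $\gamma_x|_{E_s}$ along $E_0$ is $\nu\rho|_{E_0}$.

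If $\alpha_x(s)=0$, then $\gamma_x|_{E_s}=0$, because $\Br(F)=0$. Since $\rho|_{E_0}$ has order $\ell$, it follows that $\ell\mid\nu$.
\end{proof}

\begin{lemma}\label{lem:invariants}
Let $K$ be a finite extension of $K_0$, and let $x\in V_\ell(K)$ lie over $a$. Over the completion of $\overline K(u)$ at a point $b\in\PP^1(\overline K)$, the class $\alpha_x$ is zero if $b\ne a$ and has order $\ell$ if $b=a$.
\end{lemma}

\begin{proof}
Let $R$ be the completed local ring at $b$. If $b\neq a$, then $\gamma_x$ is defined on all of $J\times_{\PP^1}\operatorname{Spec}R$. The Brauer group of this regular proper relative curve equals that of its closed fiber \cite[Th\'eor\`eme~3.1]{Brauer}, which is zero. If $b=a$, apply Lemma~\ref{lem:local} to the tautological point $s\in\mathcal T(R)$, for which $(s\cdot a)_v=1$.
\end{proof}

\subsection*{Main construction}

Let $K$ be a finite extension of $K_0$, let $\ell_0,\dots,\ell_r$ be distinct primes, and let $x_i\in V_{\ell_i}(K)$ be points whose images $a_i\in T(K)$ are distinct. Put
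\[
\alpha_i=\alpha_{x_i},\qquad \alpha=\alpha_0+\dots+\alpha_r,\qquad U=T_K\setminus\{a_0,\dots,a_r\}.
\]
Let $f:X\to\PP^1_K$ and $X_i\to\PP^1_K$ be the relatively minimal regular models of the genus one curves over $K(u)$ with classes $\alpha$ and $\alpha_i$. They are smooth projective surfaces. The surface $X$ is the torsor of class $\alpha$ over $U$, and $X_i$ is the torsor of class $\alpha_i$ over all of $T_K\setminus\{a_i\}$.

We use the following standard facts in characteristic zero \cite[Chapter~V]{CD}. Where the class of a torsor is locally trivial, its minimal model has the same geometric fiber as its Jacobian. Where the Jacobian is smooth and the local class has order $\ell$, the fiber is $\ell$ times a smooth curve of genus one. By Lemma~\ref{lem:invariants}, the singular fibers of $\overline X$ are therefore twelve irreducible nodal fibers over the roots of $D$, and multiple fibers $\ell_iF_i$ over the points $a_i$. Hence $\overline X$ has Euler number $12$ and $R^1f_*\OO_X=\OO(-1)$. So $p_g=q=0$, $b_2=10$, and
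\begin{equation}\label{eq:canonical}
\omega_{\overline X}=f^*\OO(-1)\otimes\OO\Bigl(\sum_i(\ell_i-1)F_i\Bigr).
\end{equation}

\begin{proposition}\label{prop:tate}
We have $M(X)\cong\mathbf 1\oplus\LL^{\oplus10}\oplus\LL^2$ over $K$.
\end{proposition}

\begin{proof}
\textit{Claim 1.} The group $\Pic\overline X$ is torsion-free with trivial Galois action, and $\Pic X=\Pic X_F$ for every field $F\supset K$.

The kernel of the restriction of $\Pic\overline X$ to the generic fiber is generated by the $F_i$, and each $\ell_iF_i$ is the class of a fiber. Since the $\ell_i$ are pairwise coprime, this kernel is infinite cyclic. The classes of degree zero on the generic fiber form a subgroup of $E(\overline K(u))$, and the degrees form a subgroup of $\ZZ$. So $\Pic\overline X$ has a filtration whose three graded pieces are finitely generated and torsion-free, with trivial Galois action. A unipotent automorphism of finite order of a lattice is the identity, so the action on $\Pic\overline X$ is trivial. Now $\Pic X=\Pic\overline X$ because $\Br(K)=0$. Finally $\Pic X_F$ injects into $\Pic X_{\overline F}$, which equals $\Pic\overline X$ because $q=0$.

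\textit{Claim 2.} Each $X_i$ is $K$-rational.

The surface $X_i$ is the case of the construction with one prime. By \eqref{eq:canonical} its canonical class is minus the reduced multiple fiber, so $\overline X_i$ is rational by Castelnuovo's criterion. By Claim~1 every $(-1)$-curve is Galois-stable and can be contracted over $K$. Repeating this, we reach a form of $\PP^2$ or of a Hirzebruch surface all of whose geometric line bundles are defined over $K$. Such a form is $\PP^2_K$ or a projectivized vector bundle over $\PP^1_K$.

\textit{Claim 3.} For every field $F\supset K$, the degree map on $\CH_0(X_F)$ is injective.

Put $N=\ell_0\cdots\ell_r$. Choose positive integers $n_i$ with $n_i\equiv1\pmod{\ell_i}$ and $n_i\equiv0\pmod{N/\ell_i}$. Then $n_i\alpha=\alpha_i$ and $N\alpha=0$. Let $(n,X')$ be one of the pairs $(n_i,X_i)$ or $(N,J)$. Pushing the torsor out along multiplication by $n$ gives a finite \'etale morphism
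\begin{equation}\label{eq:phi}
\varphi:X_U\to X'_U
\end{equation}
of degree $n^2$ over $U$. On the Jacobians of the fibers, $\varphi_*$ is multiplication by $n$. The closure of the graph of $\varphi$ gives homomorphisms $\varphi_*$ and $\varphi^*$ between $\CH_0(X_F)$ and $\CH_0(X'_F)$, which are the usual ones on cycles lying over $U$.

If $P$ is a closed point of $X_F$ over $U$, then $\xi=\varphi^*\varphi_*P-n^2P$ is a divisor of degree zero on the fiber through $P$, and $\varphi_*\xi=0$. Hence $n\xi$ is principal on that fiber. By the moving lemma such points generate $\CH_0(X_F)$, so
\[
n^3\zeta=n\,\varphi^*\varphi_*\zeta\qquad\text{for all }\zeta\in\CH_0(X_F).
\]
If $\deg\zeta=0$, then $\varphi_*\zeta=0$ because $X'$ is $K$-rational. So $\zeta$ is killed by $N^3$ and by every $n_i^3$. These integers have no common factor, and the claim follows.

Since $p_g=q=0$, Poincar\'e duality and Claim~1 show that the intersection form on $\Pic X$ is unimodular. Thus $X$ has a zero-cycle $\zeta$ of degree one. Apply Claim~3 to the generic point, with $F=K(X)$. By the localization sequence, $\Delta_X-X\times\zeta$ is equivalent to a sum of $2$-cycles supported on $C_k\times X$, for finitely many integral curves $C_k\subset X$. The restriction of the $k$-th cycle to $X_{K(C_k)}$ is a divisor class, which comes from some $L_k\in\Pic X$ by Claim~1. Applying localization again, we get
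\[
\Delta_X=X\times\zeta+\sum_kC_k\times L_k+\zeta'\times X
\]
for a zero-cycle $\zeta'$. So $X$ has Tate motive, and its nonzero Betti numbers are $1,10,1$.
\end{proof}

\section{The points of small degree}
\label{sec:points}

We now choose the multiple fibers so as to obtain the following result.

\begin{theorem}\label{thm:points}
For every $d\ge1$ there is an integer $c(d)$ with the following property. For any split pencil over a function field $K_0$, the main construction can be carried out over a Galois extension $K/K_0$ in such a way that:
\begin{enumerate}
\item $[K:K_0]\le c(d)$, and $\operatorname{Gal}(K/K_0)$ does not involve $\Alt$;
\item every closed point of $X$ of degree at most $d$ over $K$ lies over a root of $D$.
\end{enumerate}
\end{theorem}

We first recall two classical inequalities. Let $\Gamma$ be a smooth projective complex curve and $w$ a nonconstant rational function on it. For every finite set $\Lambda\subset\PP^1(\CC)$, the Riemann--Hurwitz formula gives
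\begin{equation}\label{eq:RH}
(|\Lambda|-2)\deg w\le2g(\Gamma)-2+|w^{-1}(\Lambda)|.
\end{equation}
If $\Gamma\to B$ has degree $\delta$ and $\CC(\Gamma)=\CC(B)(w)$, then the Castelnuovo--Severi inequality \cite[Theorem~3.11.3]{Stichtenoth} gives
\begin{equation}\label{eq:CS}
g(\Gamma)\le\delta\,g(B)+(\delta-1)(\deg w-1).
\end{equation}
Constant maps to $\PP^1$, including $\infty$, are given degree zero.

Let $\ell_0$ be the least prime greater than $d$. Put
\[
e=d\,\ell_0^{22},\qquad r=4e+2,
\]
and let $\ell_1,\dots,\ell_r$ be the first $r$ primes greater than $e$. We set $c(d)=(\ell_0\cdots\ell_r)^{22}$.

Choose $t\in K_0\setminus\CC$, and distinct constants $a_1,\dots,a_r\in\CC$ which are not roots of $D$. Choose $B^\circ$ as in Section~\ref{sec:construction} for all the primes $\ell_0,\dots,\ell_r$, so small that $t$ and $D(a_1),\dots,D(a_r)$ are units on it. For $1\le i\le r$ choose $x_i\in V_{\ell_i}(\overline K_0)$ over $a_i$, and put $K_1=K_0(x_1,\dots,x_r)$. Let $B_1$ be the smooth projective curve with function field $K_1$, and let $S\subset B_1$ be the finite set of points which do not lie over $B^\circ$. Put
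\[
H=e\,\bigl(2g(B_1)+|S|\bigr),\qquad m=H+1.
\]

The position of the last multiple fiber depends on a large integer $n$. We define $a_0\in K_0$ by
\begin{equation}\label{eq:a0}
\frac{a_0-t^m}{a_0+t^m}=t^n .
\end{equation}
For large $n$ it is different from $a_1,\dots,a_r$ and from the roots of $D$. Choose $x_0\in V_{\ell_0}(\overline K_0)$ over $a_0$, put $K=K_1(x_0)$, and let $f:X\to\PP^1_K$ be given by the main construction.

Each $K_0(x_i)$ is Galois over $K_0$, with group a subgroup of $G_{\ell_i}$. So Theorem~\ref{thm:points}(1) follows from Lemma~\ref{lem:cover}. Note that $K_1$, $S$, $H$ and $m$ do not depend on $n$, and that $[K:K_1]\le\ell_0^{22}$ for every $n$.

Suppose that (2) fails. Then there are a field $L$ with $[L:K]\le d$ and a point $P\in X(L)$ such that
\[
s=f(P)\in T(L).
\]
We have $[L:K_1]\le e$. Let $\Gamma$ be the smooth projective curve with function field $K_1(s)\subset L$, where $K_1(\infty)$ means $K_1$. We view $s$ as a map $\Gamma\to\PP^1$. Let $\Sigma\subset\Gamma$ consist of the points over $S$ and, if $s\ne\infty$, the zeros of the nonzero function $D(s)$. Since $D$ is monic, $s\in\mathcal T(\OO_{\Gamma,y})$ for every $y\notin\Sigma$.

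\begin{lemma}\label{lem:divisible}
Let $v$ be a place of $L$ over a point of $\Gamma\setminus\Sigma$. If $0\le i\le r$ and $s\ne a_i$, then $\ell_i$ divides $(s\cdot a_i)_v$.
\end{lemma}

\begin{proof}
By \eqref{eq:phi} there is a rational map $X\dashrightarrow X_i$ over $\PP^1$. The closure of its graph is proper and birational over the smooth surface $X$. By the Lang--Nishimura lemma, $P$ lifts to an $L$-point of this closure. Hence $X_i$ has an $L$-point over $s$. Since $s\in T\setminus\{a_i\}$, this means that $\alpha_i(s)=0$. Now apply Lemma~\ref{lem:local} over the completion of $L$ at $v$.
\end{proof}

The fibers over $a_1,\dots,a_r$ give a bound which is uniform in $n$.

\begin{lemma}\label{lem:height}
We have $\deg s\le H$ and $g(\Gamma)\le e\,(g(B_1)+H)$.
\end{lemma}

\begin{proof}
If $s$ is constant, then $\Gamma=B_1$ and both bounds hold. Let $h=\deg s>0$. Suppose that $y\in\Gamma$ does not lie over $S$ and that $s(y)=a_i$ for some $i\ge1$. Then $y\notin\Sigma$, because $D(a_i)$ is a unit on $B^\circ$. A place of $L$ over $y$ has ramification index at most $e<\ell_i$. So Lemma~\ref{lem:divisible} shows that $\ell_i$ divides $\ord_y(s-a_i)$, and in particular this order is at least $2$. Therefore
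\[
|s^{-1}\{a_1,\dots,a_r\}|\le rh/2+e|S|.
\]
By \eqref{eq:CS} we have $g(\Gamma)\le e\,g(B_1)+(e-1)h$. Since $r/2-2=2e-1$, inequality \eqref{eq:RH} gives
\[
(2e-1)h\le2e\,g(B_1)+2(e-1)h+e|S|.
\]
This says that $h\le H$, and the bound for the genus follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
The function $t^m$ has degree greater than $H$ on $\Gamma$, so $s\ne\pm t^m$. Hence
\[
\sigma=\frac{s-t^m}{s+t^m}
\]
is a nonzero rational function on $\Gamma$; it is $1$ if $s=\infty$. Lemma~\ref{lem:height} bounds $\deg s$, and $\Gamma\to B_1$ has degree at most $e$. So the degrees of $\sigma$ and, if $s\ne\infty$, of $D(s)$ are bounded as well. Thus there is a constant $C$, independent of $n$, $L$ and $P$, such that
\[
g(\Gamma)\le C,\qquad \deg\sigma\le C,\qquad |\Sigma|\le C.
\]
We take $n>12C$ and derive a contradiction.

Put $w=\sigma t^{-n}$. Then $\deg w\ge n-C>0$. The zeros and poles of $t$ lie in $\Sigma$, so $w$ has at most $3C$ distinct zeros and poles. Let $k$ be the number of simple zeros of $w-1$. Then $|w^{-1}(1)|\le(\deg w+k)/2$, and \eqref{eq:RH} with $\Lambda=\{0,1,\infty\}$ gives
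\[
\deg w\le5C+(\deg w+k)/2.
\]
Hence $k\ge n-11C>C$. So there is a point $y\notin\Sigma$ with $\ord_y(\sigma-t^n)=1$.

Since $t$ is a unit at $y$, the map $u\mapsto(u-t^m)/(u+t^m)$ is an automorphism of $\PP^1$ over $\OO_{\Gamma,y}$. It sends $s$ to $\sigma$ and, by \eqref{eq:a0}, $a_0$ to $t^n$. Therefore
\[
s\ne a_0,\qquad (s\cdot a_0)_y=1.
\]
In particular $a_0$ has the same reduction as $s$, so $a_0\in\mathcal T(\OO_{\Gamma,y})$. The cover $\mathcal V_{\ell_0}\to\mathcal T$ is finite \'etale, so the extension $K(s)=\CC(\Gamma)(x_0)$ of $\CC(\Gamma)$ is unramified over $y$. Since $[L:K(s)]\le d$, any place $v$ of $L$ over $y$ satisfies
\[
1\le(s\cdot a_0)_v\le d<\ell_0 .
\]
This contradicts Lemma~\ref{lem:divisible}.
\end{proof}

\section{Examples with Tate motive and no rational points}
\label{sec:examples}

To apply Theorem~\ref{thm:points} we need pencils whose singular members have a large Galois group.

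\begin{lemma}\label{lem:pencils}
Let $K_0$ be a function field and $k\ge1$. Over some finite extension of $K_0$ there are $k$ split pencils, with polynomials $D_1,\dots,D_k$, such that the Galois group of $D_1\cdots D_k$ contains $\Alt^k$. This property is preserved by every finite Galois extension whose group does not involve $\Alt$.
\end{lemma}

\begin{proof}
We prove the last statement first. Such an extension replaces the Galois group $G$ by a normal subgroup $G'$ such that $G/G'$ does not involve $\Alt$. Each factor $\Alt$ has trivial image in $G/G'$, so it lies in $G'$.

The singular plane cubics form an irreducible hypersurface of degree $12$ in $\PP^9$. The monodromy group of its intersection with a general line is $\mathfrak S_{12}$, by the uniform position theorem \cite[Chapter~III, \S1]{ACGH} applied to a general plane section. So $k$ independent generic pencils give the geometric Galois group $\mathfrak S_{12}^k$. The field $K_0$ is Hilbertian. Hence there are $k$ pencils over $K_0$, each with nine distinct base points and twelve singular members, which give this same group. Now adjoin the base points. This is a Galois extension whose group embeds in $\mathfrak S_9^k$, and so does not involve $\Alt$.
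\end{proof}

Local points exist for a general reason.

\begin{lemma}\label{lem:completions}
A smooth projective variety with Tate motive over a function field $K$ has a point over every completion $K_v$.
\end{lemma}

\begin{proof}
Choose a regular projective model near $v$ whose special fiber $\sum N_iE_i$ has simple normal crossings support. Let $E_i^\circ$ be the part of $E_i$ lying on no other component. By A'Campo's formula \cite{ACampo,Nicaise}, the Lefschetz number of the local monodromy is $\sum_{N_i=1}\chi_{\mathrm{top}}(E_i^\circ)$. The cohomology of the general fiber is spanned by algebraic cycles defined over $K$. So it lies in even degrees, the monodromy acts trivially on it, and the Lefschetz number is positive. Hence some $N_i$ equals $1$, and Hensel's lemma gives a $K_v$-point.
\end{proof}

\subsection{A surface}

Take a pencil from Lemma~\ref{lem:pencils} with $k=1$, and apply Theorem~\ref{thm:points} with $d=11$. We get a surface $X$ over a field $K$ over which $D$ is still irreducible. The residue field of a closed point of degree at most $11$ would contain a root of $D$, which is impossible. With Proposition~\ref{prop:tate} and Lemma~\ref{lem:completions}, this proves part (1) of the Theorem.

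\begin{remark}
The nodes of the twelve nodal fibers form a closed point of degree $12$. By \eqref{eq:canonical}, the surface $X$ has Kodaira dimension one.
\end{remark}

\subsection{Simply connected varieties}

We remove the fundamental group by passing to the Hilbert scheme of two points. The next lemma is proved by the diagonal argument of Ellingsrud and Str\o mme~\cite{ES}; see also Markman~\cite{Markman}. We include the proof because the ground field is not algebraically closed.

\begin{lemma}\label{lem:hilb}
Let $X$ be a smooth projective surface with Tate motive over a field of characteristic zero. Then $W=X^{[2]}$ has Tate motive.
\end{lemma}

\begin{proof}
Note that $p_g(X)=q(X)=0$. Let $\mathcal I_1,\mathcal I_2$ be the two pullbacks of the universal ideal sheaf to $W\times W\times X$, let $\pi$ be the projection to $W\times W$, and put $\mathcal C=R\pi_*R\mathcal{H}om(\mathcal I_1,\mathcal I_2)$. For ideals $I,I'$ of colength two we have $\chi(I,I')=-3$. Moreover $\Ext^2(I,I')=0$, since its dual $\Hom(I',I\otimes\omega_X)$ embeds in $H^0(\omega_X)$. So $\mathcal C$ is represented by a map of vector bundles $\mathcal A\to\mathcal B$ with $\operatorname{rk}\mathcal B-\operatorname{rk}\mathcal A=3$. Its kernel at $(I,I')$ is $\Hom(I,I')$, which has dimension one if $I=I'$ and is zero otherwise.

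The scheme defined by the maximal minors of this map is the reduced diagonal. Indeed, a point of that scheme over an Artin local ring $R$ gives a map $I\to I'$ of families of ideals which is nonzero on the closed fiber. The ideals are trivial outside a subset of codimension two, so the map is multiplication by an element of $H^0(\OO_{X_R})=R$, necessarily a unit. Thus $I\subset I'$, and the lengths show that $I=I'$. The diagonal has the expected codimension $4$, so the Porteous formula \cite[Theorem~14.4]{Fulton} gives
\[
\Delta_W=c_4(\mathcal B-\mathcal A).
\]

Composing with the decomposition of $\Delta_X$ shows that $\CH_*(W\times X)$ is generated by exterior products. Chow groups surject onto the graded pieces of the filtration of the Grothendieck group by dimension of support. So the Grothendieck group of $W\times X$ is generated by exterior products too. Writing the universal ideal sheaf in this way, we see that the class of $\mathcal C$ is an integral combination of exterior products of vector bundles on the two factors $W$. The Chern classes of such a combination are integral polynomials in Chern classes pulled back from the factors. Hence $\Delta_W$ is a sum of exterior products.
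\end{proof}

We now prove part (2). Let $k$ be the least integer with $2^k>d$, and take $k$ pencils as in Lemma~\ref{lem:pencils}, over a field $K^{(0)}$. Define integers $d_k,\dots,d_1$ by descending induction:
\[
d_k=2d,\qquad d_i=2d\,c(d_{i+1})\cdots c(d_k).
\]
For $i=1,\dots,k$ in turn, apply Theorem~\ref{thm:points} with the bound $d_i$ to the $i$-th pencil over $K^{(i-1)}$. This gives a field $K^{(i)}$ and a surface over it. Put $K=K^{(k)}$, and let $X^{(i)}$ be the base change of the $i$-th surface to $K$. We have $[K:K^{(i)}]\le d_i/(2d)$. So every closed point of $X^{(i)}$ of degree at most $2d$ lies over a root of $D_i$. By Lemma~\ref{lem:pencils}, the Galois group of $D_1\cdots D_k$ over $K$ contains $\Alt^k$. We define
\begin{equation}\label{eq:Y}
Y=(X^{(1)})^{[2]}\times\dots\times(X^{(k)})^{[2]}.
\end{equation}

The variety $Y$ has Tate motive by Proposition~\ref{prop:tate} and Lemma~\ref{lem:hilb}, and it has local points by Lemma~\ref{lem:completions}. The fundamental group of the Hilbert square of a complex surface is the first homology group of the surface \cite[\S6]{Beauville}. This group vanishes for our surfaces, since $q=0$ and their Picard groups are torsion-free. So $Y$ is simply connected.

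Suppose that $Y(L)\ne\emptyset$ with $[L:K]\le d$. Then each $X^{(i)}$ has a point over an extension of $L$ of degree at most two, so each $D_i$ has a factor of degree at most two over $L$. The Galois group of $D_1\cdots D_k$ over $L$ meets $\Alt^k$ in a subgroup of index at most $d$. Its projection to each factor $\Alt$ is intransitive, hence proper. So its index is at least $2^k>d$, a contradiction. For $d=1$ we have $k=1$ and $\dim Y=4$. This proves part (2).

\section{Examples over the function field of an arbitrary curve}
\label{sec:weil}

The examples above are defined over extensions of $K_0$. We return to $K_0$ by Weil restriction, using the following result.

\begin{proposition}[Karpenko~\cite{Karpenko}]\label{prop:karpenko}
For a finite separable extension $K/K_0$, Weil restriction of smooth projective varieties extends to a functor between the categories of integral Chow motives. In particular, $M(Y)\cong M(Y')$ implies $M(R_{K/K_0}Y)\cong M(R_{K/K_0}Y')$.
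\end{proposition}

\begin{proof}[Proof of part (3) of the Theorem]
Let $Y$ over $K$ be as in \eqref{eq:Y}, and put $Z=R_{K/K_0}Y$. Geometrically $Z$ is a product of conjugates of $Y$, so it is smooth, projective and simply connected. For every extension $L$ of $K_0$ we have $Z(L)=Y(L\otimes_{K_0}K)$. If $[L:K_0]\le d$, then $L\otimes_{K_0}K$ is a product of fields of degree at most $d$ over $K$, so $Z(L)=\emptyset$. If $L$ is a completion of $K_0$, then $L\otimes_{K_0}K$ is a product of completions of $K$, so $Z(L)\ne\emptyset$.

Let $J$ be a blow-up of $\PP^2_K$ at nine rational points, and put $Y'=(J^{[2]})^k$. It is $K$-rational, because $J^{[2]}$ is birational to $\mathbb A^2\times(\mathbb A^2/{\pm1})$. It has Tate motive by Lemma~\ref{lem:hilb}. The Betti numbers of a Hilbert square depend only on those of the surface, so $M(Y)\cong M(Y')$. By Proposition~\ref{prop:karpenko},
\[
M(Z)\cong M(R_{K/K_0}Y').
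\]
Weil restriction preserves affine spaces and dense open immersions, so $R_{K/K_0}Y'$ is $K_0$-rational. Finally, universal $\CH_0$-triviality depends only on the integral Chow motive and holds for smooth projective rational varieties. So it holds for $Z$.
\end{proof}

\begin{remark}
The motive of $Z$ is not itself a Tate motive, since the Galois group permutes the geometric factors. We do not know whether there is an example with Tate motive over $\CC(t)$, or whether the surface in part (1) can be chosen simply connected.
\end{remark}

\end{document}
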